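# Proper Surgery in Dimension Four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Taylor assigns to a proper degree one normal map $M^m\to X$ an obstruction in a group $L_m(X,w)$. It is the only obstruction when $m\ge5$, and the whole group is realized when $m\ge6$. We lower both bounds by one when the fundamental groups of $X$, including those at infinity, are good. The ends may be infinite in number and need not be tame or stable. For noncompact $X$ the result holds smoothly as well as topologically. We also prove the corresponding topological $s$-cobordism theorem and structure sequence. Finally, starting from a recently announced compact counterexample, we show that the hypothesis at infinity cannot be dropped even when $X$ is simply connected.

## INTRODUCTION

Our aim is to carry the surgery theory of [T] down to dimension four. Call a connected locally finite complex or manifold $X$ *good at infinity* if each compact $K$ lies in a compact $L$ such that
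$$\operatorname{im}\big(\pi_1(X-L,x)\to\pi_1(X-K,x)\big)$$
is a good group for every $x\in X-L$. Call $X$ *good* if in addition $\pi_1X$ is good. Good groups are recalled in Chapter 1. They include all solvable groups and all groups of subexponential growth.

For a good Poincaré duality space $X$ of dimension four we prove the following.

1. A topological normal map to $X$ is normally cobordant to a proper homotopy equivalence exactly when its obstruction in $L_4(X,w)$ vanishes. Every element of $L_5(X,w)$ is realized by a normal cobordism starting at any given equivalence. If $X$ is noncompact, both statements hold in PL and DIFF too (Theorem 3.2).
2. The structure sequence of [T] is exact in dimension four, with topological manifolds classified up to homeomorphism (Theorem 3.3).

For compact $X$ these are theorems of Freedman and Quinn [FQ, 7.1, 11.3]. The noncompact results known to us restrict the ends. The proper $h$-cobordism theorems of [F1, §10] and [FQ, §7.3] assume trivial or stable fundamental groups at infinity. Freedman [F2] obtained a smooth surgery sequence for compact spaces with a homotopy 1-skeleton deleted. That work concerns one special kind of end, and neither contains ours nor is contained in it.

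Chapter 1 supplies the geometry, a disc embedding theorem for locally finite families. Applying the compact theorem to one disc after another does not suffice, since each new disc must avoid the earlier ones and may be led back into a fixed compact set. Instead we split the whole problem into disjoint compact problems by finitely many simultaneous operations. The individual moves are those of Casson, Freedman and Quinn, and we use Clifford tori as in [PRT]. Treating widely separated groups of gropes at the same time is an idea from the controlled theory of [FQ].

Chapter 2 deduces a Whitney lemma and the proper $s$-cobordism theorem. Chapter 3 does the surgery. Its last section shows that neither half of the goodness hypothesis can be omitted. That section, and no other, depends on the preprint [O].

We use the language of [T] for proper 1-equivalences, torsion and Poincaré duality spaces, and cite its results by their three-part numbers. Manifolds are topological unless we say otherwise. General position, transversality and normal bundles are available by [FQ, Chapters 8 and 9].

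# Chapter 1. Locally Finite Families of Surfaces

## 1. Definitions and elementary results

**Definition.** A *family* in $M$ is an indexed collection of compact sets, or of maps with compact domains, of which only finitely many meet any compact subset of $M$.

Neighborhoods of the members are always taken thin enough to form a family and to keep disjoint members disjoint.

**Lemma 1.1.** *Let $\{A_i\}$ and $\{B_j\}$ be families. Let $A_i^+$ be the union of $A_i$ and the $B_j$ which meet it. Then $\{A_i^+\}$ is a family.*

*Proof.* Each $A_i^+$ is a finite union. A compact set meets finitely many $B_j$. Together with these it meets finitely many $A_i$. ∎

By a *round* we mean an operation performed on all members at once, which replaces each by finitely many compact pieces near a set obtained from it by a bounded number of such enlargements. Finitely many rounds turn families into families.

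A *system* of capped gropes is a family of framed capped gropes whose bodies are disjointly embedded and whose caps meet the bodies only along their attaching circles. Caps may meet caps. Gropes are disc-like unless called closed. A capped grope of height 0 is an immersed disc, which serves as both base and cap. We need four facts about compact objects.

**(F1)** [FQ, 2.3] A capped surface contracts, within any neighborhood, to a framed immersed disc or sphere. Surfaces crossing its caps can be pushed off the contraction within that neighborhood. All new intersections are among the pushed surfaces.

**(F2)** [FQ, 2.5] An intersection of a surface with a capped grope can be pushed down, by finger moves, to finitely many intersections with the base.

**(F3)** [FQ, 2.7] A neighborhood of a capped grope of height 2 contains capped gropes of every height with the same framed boundary.

**(F4)** [FQ, 3.8, 4.1; PRT, §1] Take a capped grope of height 4 with disjoint caps. Attach framed immersed discs to accessory circles, one for each double point. Suppose these discs are disjoint from each other and otherwise miss the grope. Then a regular neighborhood of this *capped tower* contains a locally flat disc with the same framed boundary.

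A group $\Gamma$ is *good* [FT] if it has the following property. Given a capped grope $G$ of height 1.5 and a homomorphism $\pi_1G\to\Gamma$, a regular neighborhood of $G$ contains an immersed disc with the same framed boundary whose double point loops map to 1. Groups of subexponential growth are good. The class is closed under subgroups, quotients, extensions and direct limits [FT, KQ].

**Definition.** $(M,U)$ is a *good pair* if $M$ is good at infinity, $U\subseteq M$ is open, and the fundamental group of each component of $U$ has good image in $\pi_1M$.

Until the last section we need only the case $U=M$.

**Lemma 1.2.**

1) *Being good, and being good at infinity, are invariant under proper 1-equivalence.*

2) *Let $(M,U)$ be a good pair and $\{H_i\}$ a family of path connected sets in $U$. There are compact sets $K_i$, disjoint from $H_i$, such that $\pi_1H_i$ has good image in $\pi_1(M-K_i)$ and every compact set lies in all but finitely many $K_i$.*

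*Proof.* Under a proper 1-equivalence, a sufficiently long bonding homomorphism of either space factors, up to conjugation, through a long bonding homomorphism of the other. Its image is thus a subquotient of a good group. This proves 1).

For 2), take an exhaustion $\emptyset=C_0\subseteq C_1\subseteq\cdots$. Let $L_n$ correspond to $C_n$ as in the definition, with $L_0=\emptyset$. Put $K_i=C_n$ for the largest $n\le i$ with $H_i\cap L_n=\emptyset$. ∎

**Example.** Remove from $S^4$ the intersection of nested copies of $S^1\times D^3$, each running twice around the one before. The system at infinity is $\mathbb Z\xleftarrow{2}\mathbb Z\xleftarrow{2}\cdots$. This manifold is good, although its end is not even semistable.

## 2. The separation of gropes

**Lemma 1.3.** *Any neighborhood of a system of capped gropes $G_i$ of height $n+2$ contains a family of pairwise disjoint capped gropes of height $n$ with the same framed boundaries. It is obtained by contractions and pushing off.*

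*Proof.* Join $i$ to $j$ when $G_i$ meets $G_j$. This graph is countable and locally finite. So there is a function $h$ from its vertices to $\mathbb N$, with finite level sets, such that $|h(i)-h(j)|\le1$ whenever $i$ and $j$ are at distance at most 2. Call $G_i$ even or odd according to the parity of $h(i)$.

Contract all top stage surfaces of the even gropes at once, and push off only the caps of the odd gropes. Then contract the top stages of the odd gropes. Even gropes now miss odd ones. If two gropes of the same parity meet, then either they met originally or, by (F1), both met one even grope. In either case they have the same value of $h$.

The level sets of $h$ therefore give a family of disjoint compact blocks. Work separately in a thin neighborhood of each block. Contract its finitely many top stage surfaces in turn, each time pushing off the caps of the surfaces not yet contracted. The resulting discs are pairwise disjoint. ∎

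**Definition.** Let $\{D_i\}$ be a family of framed immersed discs in a 4-manifold $M$, with disjoint embedded boundaries in $\partial M$. *Dual capped surfaces* are a system of closed capped surfaces $T_i$ such that the body of $T_i$ meets $\bigcup D_j$ in one transverse point, lying on $D_i$. The caps may meet the discs.

**Lemma 1.4.** *Suppose $\{D_i\}$ has dual capped surfaces, and let $n\ge0$. Any neighborhood of these data contains*

1) *a family of pairwise disjoint capped gropes $G_i$ of height $n$ with the framed boundaries of the $D_i$, and*

2) *a family of framed immersed spheres $S_i$ such that $S_i$ meets $\bigcup G_j$ in one point, on the base of $G_i$.*

*Proof.* By induction on $m$ we construct systems $\{G_i\}$, of height $m$, and $\{T_i\}$ with two properties. The body of $T_i$ meets $\bigcup G_j$ in one point, on the base of $G_i$. The caps of the $T_i$ meet the $G_j$ only in caps. For $m=0$ this is the hypothesis. The inductive step takes three rounds.

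a) Contract a parallel copy of each $T_i$ to a sphere $S_i$, and push the caps of the $G_j$ off it. The $S_i$ satisfy 2) and miss the bodies of the $T_j$.

b) Wherever a cap of some $T_i$ meets $G_j$, push the intersection down and tube into copies of $S_j$. The caps of the $T_i$ now miss the $G_j$ altogether, and they still miss the bodies of the $T_j$.

c) At each double point among the caps of the $G_j$, push one sheet down to the base beneath the other sheet. Tube it into parallel copies of the $T_i$ dual to that base, leaving one copy of each $T_i$ unused. Give a trivial capped handle to any cap which receives no tube.

By b), the old caps have become disjoint embedded surfaces, and the new caps meet only caps. This completes the step.

Stop at $m=n+2$, perform a) once more, and apply Lemma 1.3 away from the spheres $S_i$. ∎

## 3. The disc theorem

**Theorem 1.5.** *Let $(M,U)$ be a good pair of dimension 4. Let $\{D_i\}$ be a family of framed immersed discs with dual capped surfaces, all in $U$. Then the framed circles $\partial D_i$ bound a family of disjoint locally flat discs in $M$. These discs have a geometrically dual family of framed immersed spheres.*

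*Proof.* Take $G_i$ and $S_i$ from Lemma 1.4 with $n=2$. Choose a collar of $\partial G_i$ in its base, containing the point $S_i\cap G_i$. The collars will never be altered. Let $H_i$ be a regular neighborhood of the rest of $G_i$. The $H_i$ are disjoint and miss the $S_j$. Choose $K_i$ by Lemma 1.2.

Inside $H_i$ raise the height to 8, and apply Lemma 1.3 to the top four stages. We get four stages surmounted by disjoint capped gropes of height 2. The image of $\pi_1H_i$ in $\pi_1(M-K_i)$ is good. So each upper grope can be replaced by an immersed disc whose double point loops die in $M-K_i$. This gives disjoint capped gropes $G_i'$ of height 4, with disjoint caps.

Choose disjoint accessory circles on the caps. Those on $G_i'$ bound immersed discs in $M-K_i$. By the choice of the $K_i$, these discs $C_l$ form a family. Correct their framings by boundary twisting. Remove their intersections with the $G_j'$ by pushing down and tubing into the $S_j$.

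The $C_l$ may still meet one another. A small Clifford torus at the double point belonging to $C_l$ meets $C_l$ once and misses the other discs. Its two meridional discs each cross a grope cap once. Push these crossings down and tube into the $S_j$. The tori are now dual capped surfaces for the $C_l$ in the exterior of $\bigcup G_j'$.

Apply Lemma 1.4 in that exterior with $n=0$. The $C_l$ become pairwise disjoint and acquire dual spheres $S_l'$ there. We now have a family of disjoint capped towers. Remove the intersections of the $S_i$ with the $C_l$ by tubing into the $S_l'$. Then $S_i$ meets the towers only at its point on the collar. Finally apply (F4) in disjoint neighborhoods of the towers with the collars removed. ∎

# Chapter 2. The Whitney Lemma and Proper $s$-Cobordisms

## 1. Intersections

We describe the locally finitely generated free modules of [T, §1.5] geometrically, in the manner of Quinn. A based module is a family of points. A morphism is a family of signed paths from the points of one module to those of another. Two morphisms are equal if their difference falls into cancelling pairs joined by a *family* of homotopies rel endpoints. Joining the points to a tree by a family of paths recovers the tree modules and map-germs of [T].

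The intersection points of two families $A,B$ of framed immersed spheres define a morphism $\lambda(A,B)$. We call the families *algebraically dual* if $\lambda(A,B)=1$. This means that, apart from one point of each $A_i\cap B_i$, the intersections are paired by a family of possibly singular Whitney discs.

**Theorem 2.1.** *Let $(M,U)$ be a good pair of dimension 4. Let $A$ and $A^t$ be geometrically dual families of framed immersed spheres in $U$. Suppose some of the double points of $\bigcup A_i$ are paired by a family of Whitney discs in $U$.*

*Then the same pairs have a family of disjoint, framed, embedded Whitney discs in $M$ whose interiors miss $A$. Moreover $A$ has a geometrically dual family missing these discs.*

*Proof.* Let $E$ be the exterior of $A$. A family of paths can be pushed off $A$ by general position. A family of discs with boundaries in $E$ can be moved off $A$ by one round of tubing into $A^t$. So $E\subseteq M$ is a proper 1-equivalence, and $(E,E\cap U)$ is a good pair.

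Make the Whitney circles disjoint and embedded. Frame the discs by boundary twisting, and tube them off $A$. Take a Clifford torus at one point of each pair, and cap it with meridional discs tubed into $A^t$. These are dual capped surfaces, so Theorem 1.5 applies in $E$. Remove the intersections of $A^t$ with the resulting discs by tubing into the dual spheres of those discs. ∎

**Corollary 2.2.** *In Theorem 2.1 suppose only that $A^t$ is algebraically dual to $A$ in $U$. Then a family of regular homotopies removes the paired double points and leaves just the unpaired ones. The resulting spheres have a geometrically dual family.*

*Proof.* We use Casson's device. Take framed Whitney discs for the excess points of $A\cap A^t$. Push $A$ off each disc across its boundary arc on $A$. Then move $A^t$ across the discs. After these rounds the families are geometrically dual, and $A$ has changed only by finger moves.

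Apply Theorem 2.1 to the given pairs and those made by the finger moves. Then do all the Whitney moves. ∎

## 2. The $s$-cobordism theorem

Consider three kinds of isomorphism between based modules:

a) a bijection of bases along a family of signed paths;

b) $1+u$, where $u$ maps one part of the basis into the span of the complementary part and vanishes on the latter;

c) a direct sum of finite invertible integer matrices, whose paths run in a family of finite trees, one tree for each matrix.

**Lemma 2.3.** *An isomorphism with zero torsion becomes, after adding an identity, a finite composite of isomorphisms of these kinds.*

*Proof.* Let $T$ be the tree and $R$ the tree of group rings. In [T, §1.5] the Whitehead group is $\bar K_1(R)$ modulo diagonal automorphisms of kind a), and
$$K_1(T)\to K_1(R)\to\bar K_1(R)\to K_0(T)$$
is exact. After stabilizing, our isomorphism is therefore a composite of one of kind a), an automorphism trivial in $K_1(R)$, and an isomorphism $\theta\colon F\to F'$ defined over $T$ with integer entries. The second factor is stably a product of commutators. By Whitehead's lemma it is stably a product of maps of kind b). It remains to factor $\theta$.

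Choose spheres of radii $r_1<r_2<\cdots$ about a root of $T$, missing the basis points, so that no path of $\theta$ or $\theta^{-1}$ meets two of them. Cut $T$ at the radii $r_{10k}$ into finite trees $Q$. Let $p_Q$ be the projection of $F$ onto its part $F_Q$ over $Q$, and put $e_Q=\theta p_Q\theta^{-1}$. Let $J$ consist of the basis points of $F'$ whose radius lies in some interval $(r_{10k-1},r_{10k+1})$.

Suppose $b\notin J$ is a basis point over $Q$. Then $\theta^{-1}b\in F_Q$, and the $b$-coordinate of $\theta y$ depends only on $p_Qy$. So each of our projections fixes or kills $b$, and each preserves the span of $J$.

Divide $J$ into finite blocks, according to $k$ and to the component of $\{|x|>r_{10k-3}\}$. The $e_Q$ preserve the span of each block, and the convex hulls of the blocks form a family. The images of the $e_Q$ split each such span into free abelian groups. Choosing adapted bases is a change of kind c). After it, $\theta$ takes each $F_Q$ onto the span of finitely many basis elements, so $\theta$ is of kind c) too. ∎

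**Theorem 2.4.** *Let $(W;M,M')$ be a 5-dimensional proper $h$-cobordism, a product over $\partial M$, with $M$ good. If $\tau(W,M)=0$, then the product structure extends to a homeomorphism $W\cong M\times I$.*

*Proof.* The plan is that of the compact case [FQ, 7.1].

*Step 1: only 2- and 3-handles.* Exhaust $W$ by compact submanifolds. Use [FQ, 9.1] to put finite handle structures first on disjoint collars of their frontiers, and then on the compact pieces between. The handles lie in a family of finite subhandlebodies. They can therefore be ordered by index and remain a family.

Join the 0-handles to $M$ by a family of disjoint arcs in the level above the 1-handles. Introduce a cancelling $(1,2)$-pair along each arc, and cancel the 0-handles.

Since $M\subseteq W$ is a proper equivalence, there is now a family of disjoint circles, each crossing its own 1-handle once and no other, with a family of null-homotopies in $W$. The level $L$ above the 2-handles includes in $W$ by a proper 1-equivalence. So the circles bound a family of immersed discs in $L$. One round of pushing double points off the free boundaries makes these discs disjoint and embedded. Introduce a cancelling $(2,3)$-pair near each disc, and cancel the 1-handles.

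Do the same from $M'$. The middle level $L$ is good. It contains the belt spheres $A$ of the 2-handles and the attaching spheres $B$ of the 3-handles. The boundary isomorphism $C_3\to C_2$ is $\lambda(B,A)$.

*Step 2: algebraic duality.* Add a family of cancelling pairs and use Lemma 2.3. A change of kind a) is a change of labels, orientations and base paths. A change of kind b) is one round of slides of some 3-handles over the others. A change of kind c) takes finitely many slides and changes of orientation in each block. These occur near the spheres of that block and a tree joining them, and such neighborhoods can be taken disjoint. So we may assume $\lambda(B,A)=1$.

*Step 3: geometric duals.* The exterior of $A$ in $L$ is the exterior of a family of circles in $M$. It therefore includes in $L$ by a proper 1-equivalence. Hence $A$ has a geometrically dual family $\hat A$, perhaps unframed. The same holds for $B$, and remains true after any isotopy of $B$.

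Let $B'$ be a parallel copy of $B$, and take a family of Whitney discs for the excess points of $A\cap B'$. Tube them off $A$ using $\hat A$. Frame them by twisting about their arcs on $B'$. Push $B$ off them across their arcs on $A$; this is an isotopy of $B$. Moving $B'$ across the discs gives framed geometric duals $A^t$ for $A$ which miss $B$.

Next take a parallel copy $A'$ of $A$ and Whitney discs for the excess points of $A'\cap B$. Tube them off $B$ using its duals, and then off $A$ using $A^t$. Frame them by twisting about $A'$. Moving $A'$ across them gives framed geometric duals for $B$ which miss $A$.

Theorem 2.1 now applies to $A\cup B$. The Whitney moves have a family of disjoint supports, so together they form an ambient isotopy of $B$. Afterwards $A_i$ meets $B_i$ once and meets no other $B_j$. The handles cancel in a family of disjoint pairs. ∎

# Chapter 3. Surgery

## 1. The fundamental theorem in dimension five

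Fix a subgroup $c$ of the proper Whitehead group of $X$, invariant under the involution. All torsions are measured in that group and assumed to lie in $c$, including those of Poincaré duality. An *equivalence* is a proper homotopy equivalence with torsions in $c$.

In this section and the next, **CAT is TOP, or else CAT is PL or DIFF and $X$ is noncompact.**

**Theorem 3.1.** *Let $F\colon(W;M,M')\to(Z;X,X')$ be a degree one CAT normal map to a Poincaré triad of dimension 5, which is an equivalence of pairs on $M'$. Suppose $X$ is good and $X\subseteq Z$ is a proper 1-equivalence. Then $F$ is normally cobordant, rel $M'$, to an equivalence of triads.*

*Proof.* Take CAT = TOP first. We follow Case 2 of [T, 3.1.2], which is modelled on [W, Chapter 4], with $k=2$.

By [T, 3.1.1 and 1.5.5] and trivial surgeries, we may assume that $W\to Z$ and $M\to X$ are properly 2-connected, and that the only kernels form an exact sequence of based free modules
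$$0\to K_3(W,M)\to K_2(M)\to K_2(W)\to0.$$
A preferred basis of $K_3(W,M)$ is represented by a family of framed immersions $e_i\colon(D^3,S^2)\to(W,M)$. None of this requires $k>2$. Note that $M$ is good and that $M\subseteq W$ is a proper 1-equivalence.

We must embed the boundary spheres $a_i$. Put the $e_i$ in general position. Their double arcs pair all the double points of $\bigcup a_i$. The Whitney circle belonging to an arc of $e_i\cap e_j$ dies in $e_i(D^3)\cup e_j(D^3)$. So the Whitney circles bound a family of discs in $W$, and hence a family of discs in $M$.

Duality identifies $K_2(W)$ with $K_3(W,M)^*$, and identifies the second map of our sequence with intersection against the $a_i$. That map splits. Thus there are classes in $K_2(M)$ algebraically dual to the $a_i$. By [T, Lemma 3.1.2] they are represented by a family of framed immersed spheres. Corollary 2.2 now moves the $a_i$, by a family of regular homotopies, to disjoint embeddings with geometric duals.

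Attach 3-handles along the $a_i$, obtaining $(W_1,N)$. Because of the geometric duals, the exterior of the $a_i$ includes in $M$ by a proper 1-equivalence. It is also the exterior of a family of circles in $N$. So $N\to X$ is a proper 1-equivalence.

The rest needs only general position and duality. Intersection with the $a_i$ maps $K_2(M)/\langle a_i\rangle$ isomorphically to $\langle a_i\rangle^*$, so $K_*(N)=0$. The module $K_2(W_1)=K_2(W)$ is free, and its preferred basis is represented by a family of disjoint framed 2-spheres in the interior of $W_1$. Surgery on them has codimension 3 and preserves the proper 1-type. By the exact sequences at the end of [T, 3.1.2], it kills $K_2$ and $K_3$.

All bases were preferred, so the sum and duality formulas put the torsions in $c$, exactly as in [W, Chapter 4]. The proper Hurewicz and Whitehead theorems finish the topological case.

Now let CAT be DIFF or PL. The bundle map gives a CAT reduction of the stable normal bundle of the topological cobordism just built. It extends the given reductions on $W$ and $M'\times I$.

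The face $N$ is connected and noncompact, so it has homotopy dimension at most 3 relative to its boundary. The map $\mathrm{TOP}(4)/\mathrm O(4)\to\mathrm{TOP}/\mathrm O$ is 3-connected [Q], and likewise for PL. So the reduction destabilizes over $N$, rel boundary. By Lashof's theorem for open manifolds [L; FQ, §8.7], it comes from a CAT structure on $N$.

The boundaries of the two remaining 5-dimensional faces now have CAT structures. By [KS, Essay IV] we can realize the reduction on these faces rel boundary, and then on the 6-dimensional cobordism. ∎

## 2. Obstructions and the structure sequence

Recall that $L^c_m(X,w)$ is the bordism group of $m$-dimensional surgery maps over $X$ which are equivalences on the boundary [T, §3.2]. We use one more construction of [T].

**(P)** In dimensions at least 5, a surgery map $W\to Z\to X$ can be changed by a bordism rel boundary so that $Z\to X$ is a proper 1-equivalence.

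This is the low-dimensional surgery on the target in the proof of [T, 3.1.3]. It rests on [T, 2.3.2 and 2.3.3], and is already applied there to a face of dimension 5.

**Theorem 3.2.** *Let $(X,\partial X)$ be a Poincaré duality pair of dimension 4 with $X$ good.*

1) *Let $f\colon(M,\partial M)\to(X,\partial X)$ be a proper degree one CAT normal map which is an equivalence on the boundary. Its class in $L_4^c(X,w)$ is zero if and only if $f$ is normally cobordant rel boundary to an equivalence.*

2) *Suppose $f$ is an equivalence and $\alpha\in L_5^c(X,w)$. Then there is a CAT normal cobordism rel boundary from $f$ to another equivalence, with obstruction $\alpha$.*

*Proof.* In 1), a normal cobordism to an equivalence is a null-bordism. Conversely, take a null-bordism $(W;M,M')\to(Z;X,X')\to X$. By (P) we may suppose $Z\to X$ is a proper 1-equivalence. Then $X\subseteq Z$ is one too. Apply Theorem 3.1 and restrict the resulting cobordism to the face over $X$.

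For 2) we use Quinn's argument, as in [T, 3.2.4]. Join a representative of $-\alpha$ to $f\times\mathrm{id}_I$, away from $X\times1$, and apply (P). Now $X\times1$ includes in the target by a proper 1-equivalence. Apply Theorem 3.1, keeping the rest of the boundary fixed.

The face over $X\times1$ sweeps out a normal cobordism from $f$ to an equivalence. Its union with a problem of class $-\alpha$ is bordant to an equivalence. Its class is therefore $\alpha$. ∎

**Theorem 3.3.** *Let $X$ be a good simple Poincaré duality space of dimension 4, with a CAT reduction of its Spivak fibration. Then*
$$\cdots\to L_5^s(X,w)\to\mathcal S_{\mathrm{CAT}}(X)\to[X,F/\mathrm{CAT}]\to L_4^s(X,w)$$
*is exact in the sense of [T, 3.2.5]. Here $\mathcal S_{\mathrm{TOP}}(X)$ consists of simple proper homotopy equivalences $N\to X$ up to homeomorphism over $X$ and proper homotopy. In PL and DIFF they are taken up to proper $s$-cobordism.*

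*Proof.* Transversality identifies $[X,F/\mathrm{CAT}]$ with normal cobordism classes. Exactness there is Theorem 3.2, part 1). Part 2) defines the action of $L_5^s$.

By [T, 3.2.1] in dimension 5, a normal cobordism between equivalences with zero obstruction can be changed rel boundary into a proper $s$-cobordism. Hence the action is well defined on $s$-cobordism classes, and its orbits are the fibres of the normal invariant. The terms further left involve only dimensions at least 5. In TOP, Theorem 2.4 replaces $s$-cobordism by homeomorphism. ∎

**Remark.** Exotic structures on $\mathbb R^4$ prevent the last replacement in DIFF. Donaldson's theorem shows that noncompactness is needed in the smooth case of Theorem 3.2.

## 3. The two halves of the hypothesis

We take the following compact statement from [O, §2, "The marked chamber" and its corollary].

**(O)** There is a compact connected oriented smooth 4-manifold $D$, with connected boundary $S$, having these properties.

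* $H=\pi_1D$ is free, and $D$ has the homotopy type of a graph wedged with $2q$ two-spheres. The module $\pi_2D$ has a basis of $q$ hyperbolic pairs of framed immersed spheres with zero self-intersections.
* Attaching 3-cells along this basis gives a Poincaré pair $(P,S)$ with $P\simeq BH$. The *marking* $\pi_1S\to H$ is onto and induces an isomorphism on first homology.
* No compact oriented topological 4-manifold with boundary $S$ is homotopy equivalent to $BH$ compatibly with the marking.

The rank $r$ of $H$ is at least 2, since $\mathbb Z$ is good.

**Theorem 3.4.** *Assume (O). There are connected noncompact simple Poincaré pairs $(X,\partial X)$ of dimension 4 such that*

1) *$X$ is simply connected at infinity, in the first example;*

2) *$X$ is simply connected, in the second.*

*Each is the target of a smooth proper degree one normal map which is the identity on the boundary and has zero obstruction in $L_4^s(X)$. Neither is properly homotopy equivalent, rel boundary, to a topological manifold.*

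The first example is immediate from (O). The second needs a new construction, since $H$ must be visible at infinity while dying in $X$. We recover it in a finite cover of the end. The device of capping all copies of $S$ but one comes from the reflection argument of [O].

We use Freedman's end theorem [F1; FQ, §11.9].

**(E)** An isolated simply connected end of a 4-manifold, having a closed neighborhood with compact boundary and finitely generated homology, has a neighborhood $S^3\times[0,\infty)$.

**Lemma 3.5.** *No compact connected oriented 4-manifold $V$ with boundary $S$ has $\chi(V)=1-r$ and $\pi_1V\cong H$ compatibly with the marking.*

*Proof.* The pair $(V,S)$ would be 1-connected. By duality, $H^i(V)=0$ for $i\ge3$ and all local coefficients. The only kernel of $V\to BH$ would then be $\pi_2V$, stably free of rank $\chi(V)-\chi(BH)=0$. Finitely generated projective $\mathbb ZH$-modules are free [B], so $\pi_2V=0$. Thus $V\simeq BH$, contrary to (O). ∎

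*Proof of Theorem 3.4.* Give $P$ a manifold collar on $S$, over which $D\to P$ is the identity. The stable normal bundle of $D$ extends over the 3-cells, so this is a normal map. Its kernel form is hyperbolic. By stable surgery [CS], it is normally cobordant rel the collar to a homotopy equivalence after connected sum with the identity of finitely many copies of $S^2\times S^2$.

Each example below is the identity outside a family of copies of $D\to P$. Since $\mathrm{Wh}(H)=0$, its target is a simple Poincaré pair by gluing [T, 2.1.3, 2.1.4]. Stabilizing in each copy does not change the bordism class, so its obstruction vanishes.

For 1), delete a point of the collar from $D$ and $P$. By (E), a manifold properly equivalent to the target rel boundary could be compactified by a point. The result would contradict Lemma 3.5.

We prove 2) in four steps.

*Step 1: a branched cover.* Choose $r$ disjoint arcs in $S^2$ and cross them with $[1,\infty)$, getting strips numbered $1,\dots,r$. In each block $S^2\times[j,j+1]$ also place small discs numbered $1,\dots,r$, all disjoint. Form the branched cover with sheets $0,\dots,r$ in which crossing strip $i$ or disc $i$ exchanges sheets $0$ and $i$.

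The cover of a block is $(S^2\times I)\,\#\,r(S^1\times S^2)$. Its fundamental group is free, and the word of a loop is read from its crossings with the $r$ spheres lying over the discs.

In block $j$ choose a wedge $\Gamma_j$ of $r$ circles, whose $i$th circle crosses disc $i$ once, strip $i$ once, and nothing else. It lifts to $r+1$ copies $\Gamma_j^0,\dots,\Gamma_j^r$. Reading crossings shows:

$(*)$ $\Gamma_j^0$ maps isomorphically to the fundamental group of the covered block. Each other $\Gamma_j^l$ has cyclic image.

Next join the boundary of disc $i$ to an edge of a strip $i'\ne i$ by a Montesinos move [Mo]. That is, take a small ball, missing $\Gamma_j$, which meets the branch set in one arc of each, and give the two arcs three half twists. Their monodromies $(0\,i)$ and $(0\,i')$ satisfy the braid relation, so the cover extends. The preimage of the ball is a union of balls both before and after the move. Hence the covering manifold and $(*)$ are unchanged.

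Do this for every disc. The branch set now consists of $2r$ proper rays. Regard $S^2\times[1,\infty)$ as part of $\mathbb R^3$, and let $E$ be the exterior of the rays in $\mathbb R^3$. Its fundamental group is normally generated by meridians, and these slide off the initial points of the rays. So $E$ is simply connected.

*Step 2: the example.* Put the $\Gamma_j$ in the interior of $E\times I$. Choose a wedge $\Gamma$ in the collar of $P$ representing a basis of $H$. Replace a regular neighborhood of each $\Gamma_j$ by a copy of the exterior of $\Gamma$ in $P$, identifying the boundaries through an identification of the two regular neighborhoods. Call the result $X$.

The same construction with $D$ gives the normal map. The replacements do not change fundamental groups, so $X$ is simply connected.

Suppose $g\colon N\to X$ is a proper homotopy equivalence which is the identity on the boundary. Its inverse and the homotopies may be taken rel boundary.

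The cover of Step 1 induces a finite unbranched cover of the end of $X$. Along the boundary of this cover attach:

* the neighborhoods of the branch set, crossed with $I$;
* at each of $0,1\in I$, the handlebody which fills each covered block by $(D^3\times I)\,\natural\,r(S^1\times D^3)$;
* a copy of $-D$ on the boundary component $S$ belonging to each $\Gamma_j^l$ with $l\ge1$;
* a copy $Q_j$ of $Q$ on the boundary component belonging to $\Gamma_j^0$.

Here $Q$ is simply connected, $\partial Q=S$ and $\chi(Q)=1+r$. To construct it, surger $S$ along $r$ curves to a homology sphere, and cap the trace with a contractible manifold [F1].

Call the result $\hat X$. It is a connected sum of $S^3\times(1,\infty)$ with closed Poincaré complexes $C_j$, one in each block. By $(*)$ and van Kampen's theorem,
$$\pi_1(C_j-\operatorname{int}Q_j)=H$$
with the given marking, and each copy of $-D$ has cyclic image in this group. Also $\pi_1C_j=1$.

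Block $j$ is obtained from $\#\,r(S^1\times S^3)$ by replacing the $r+1$ graph neighborhoods. Each of the replacements with $l\ge1$ adds $2q$ to the Euler characteristic, and the one with $l=0$ adds $2r$. So $\chi(C_j)=2+2qr$. The $qr$ hyperbolic pairs in the copies of $-D$ are therefore a basis of $H_2(C_j)$.

Pull the cover back to $N$ and make the same attachments. We get $\hat g\colon\hat N\to\hat X$, a proper homotopy equivalence near infinity. Its inverse and homotopies respect the attached pieces and their complements.

*Step 3: cutting off the core.* The end of $\hat N$ is simply connected. Apply Corollary 2.2 in a closed neighborhood of this end, with $U$ the interiors of the copies of $-D$ which lie far out. Parallel copies of the pairs serve as algebraic duals.

All but finitely many of the pairs are then represented by a family of $S^2\times S^2$ summands. Removing these summands leaves an end with finitely generated homology, so (E) applies.

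Hence there are flat 3-spheres $\Sigma\subset\hat N$, arbitrarily far out and missing the summands, with the following property. The outer side of $\Sigma$, capped with a ball, is a connected sum $R$ of $\mathbb R^4$ with all but finitely many of our summands. Fix $\Sigma$ so far out that the inverse of $\hat g$ and the homotopies are defined on its whole outer side.

All but finitely many of the summands in $R$ come from copies of $-D$ lying in $R$. For those use the original immersed pairs, with Whitney discs inside the copies. For the others use the embedded pairs. This is a hyperbolic basis of $H_2(R)$. As $R$ is simply connected, finitely many further Whitney discs pair the intersections involving the exceptional spheres.

*Step 4: recovering a compact manifold.* Choose $k$ so large that $\Sigma$, the exceptional spheres and these further discs lie over blocks preceding $k$, or in the added ball. Require also that the copies of $-D$ and $Q$ in block $k$ lie in $R$. Put $V=R-\operatorname{int}Q_k$.

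All the $C_j$ are simply connected, so $\hat g$ induces a homomorphism $\pi_1V\to H$. It is onto because $S\subset V$.

It is also injective. A loop in its kernel dies in $\hat N-\operatorname{int}Q_k$, by applying the inverse of $\hat g$ to a null-homotopy. But $\pi_1V$ is a free factor of the fundamental group of that manifold, since $\Sigma$ is a separating 3-sphere. So $\pi_1V\cong H$, with the right marking.

Let $U\subset V$ be the union of three kinds of open set: the part over blocks before $k$ together with the ball, the part over blocks after $k$, and the interiors of the copies of $-D$ in block $k$. The first two have trivial image in $H$, and the last have cyclic images. Thus $(V,U)$ is a good pair. It contains our hyperbolic basis and all its Whitney discs.

By Corollary 2.2 the basis is represented by a family of $S^2\times S^2$ summands of $V$. Remove them, and use (E) to add a point at infinity. This gives a compact manifold $\bar V$ with boundary $S$ and marked fundamental group $H$.

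The closed manifold $\bar V\cup_SQ$ is simply connected and has no second homology. So
$$\chi(\bar V)=2-\chi(Q)=1-r,$$
contradicting Lemma 3.5. ∎

**Remarks.** The simply connected example has nonempty boundary, and we do not know one without boundary. Theorem 3.4 shows that neither half of the hypothesis can be deleted from Theorem 3.2. It does not say that every problem over a space which is not good is unsolvable; compare [F2].

## Bibliography

[B] H. Bass, *Projective modules over free groups are free*, J. Algebra 1 (1964), 367–373.

[CS] S. Cappell and J. Shaneson, *On four dimensional surgery and applications*, Comment. Math. Helv. 46 (1971), 500–528.

[F1] M. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982), 357–453.

[F2] M. Freedman, *A surgery sequence in dimension four; the relations with knot concordance*, Invent. Math. 68 (1982), 195–226.

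[FQ] M. Freedman and F. Quinn, *Topology of 4-Manifolds*, Princeton University Press, 1990.

[FT] M. Freedman and P. Teichner, *4-manifold topology I: Subexponential groups*, Invent. Math. 122 (1995), 509–529.

[KQ] V. Krushkal and F. Quinn, *Subexponential groups in 4-manifold topology*, Geom. Topol. 4 (2000), 407–430.

[KS] R. Kirby and L. Siebenmann, *Foundational Essays on Topological Manifolds, Smoothings, and Triangulations*, Ann. of Math. Studies 88, 1977.

[L] R. Lashof, *The immersion approach to triangulation and smoothing*, Proc. Sympos. Pure Math. 22 (1971), 131–164.

[Mo] J. Montesinos, *Three-manifolds as 3-fold branched covers of $S^3$*, Quart. J. Math. 27 (1976), 85–94.

[O] OpenAI, *A PD4 group without an aspherical manifold model*, preprint, 24 September 2026, github.com/openai/math.

[PRT] M. Powell, A. Ray and P. Teichner, *The 4-dimensional disc embedding theorem and dual spheres*, arXiv:2006.05209.

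[Q] F. Quinn, *Ends of maps III: Dimensions 4 and 5*, J. Differential Geom. 17 (1982), 503–521.

[T] L. Taylor, *Surgery on Paracompact Manifolds*, thesis, Berkeley, 1971; arXiv:1608.05683.

[W] C. T. C. Wall, *Surgery on Compact Manifolds*, Academic Press, 1970.
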